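\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Sn}{\mathbb S^{n-1}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\capm}{cap}

\title{A sharp density Frankl--R\"odl theorem on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(x_1,\dots,x_k)$ be a random rotation of $k$ linearly independent unit vectors in $\R^n$
with Gram matrix $R\succeq\diag(p_1,\dots,p_k)\succ0$. For $n\ge 4k$ and arbitrary measurable
sets $A_i\subseteq\Sn$ we prove
\[
1-\Pr(x_i\in A_i\ \forall i)^{2/n}\le
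\Bigl(1+O\bigl(\tfrac kn\log\tfrac nk\bigr)\Bigr)\sum_{i=1}^k\frac{1-\sigma(A_i)^{2/n}}{p_i}.
\]
This extends the density theorem of Guruswami and Li from polynomially small to exponentially
small sets, and from inductive configurations to all linearly independent ones. It gives the
optimal exponent in their theorem on regular simplices. For fixed configurations with
nonpositive inner products it shows that, at exponentially small densities, caps minimize the
number of copies up to a factor polynomial in $n$. In particular, for fixed $k$ the largest
measure of a set with no $k$ pairwise orthogonal vectors is $n^{O(1)}(1-1/k)^{n/2}$, which
closes a gap left by Zakharov. The proof is a heat flow argument on $SO(n)$.
\end{abstract}

\section{Introduction}

Let $\sigma$ be the uniform probability measure on $\Sn$, and let $2\le k<n$. Fix unit vectors
$v_1,\dots,v_k\in\R^n$ with Gram matrix $R=(v_i\cdot v_j)$. A \emph{copy} of $R$ is a $k$-tuple
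in $\Sn$ with this Gram matrix. If $U$ is Haar distributed on $SO(n)$ and $x_i=Uv_i$, then
$(x_1,\dots,x_k)$ is a uniformly random copy. Put
\[
P_R(A_1,\dots,A_k)=\Pr(x_1\in A_1,\dots,x_k\in A_k),\qquad P_R(A)=P_R(A,\dots,A).
\]
All sets are measurable. Changing them by null sets does not change $P_R$, so we may take them
to be Borel. Except in Section~\ref{sec:limits}, $R$ is positive definite. Equivalently, the
$v_i$ are the vertices of a nondegenerate simplex of circumradius less than $1$. We write
$R_{k,r}$ for the matrix whose off-diagonal entries all equal $r\in(-\frac1{k-1},1)$.
The problem is to bound $P_R$ from below in terms of the measures of the sets.

\subsection{Previous results}

\paragraph{Counting copies.}
Guruswami and Li \cite{GL} proved that $P_R(A)=\Omega_R(\sigma(A)^{C_R})$ when
$\sigma(A)\gg n^{-\epsilon_R}$ and $R$ is \emph{inductive}, meaning that $R_{ij}$ depends only
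on $\min(i,j)$ for $i\neq j$. Their main example is $R_{k,r}$. For $r>0$ their exponent equals
$\frac2{1-r}\sum_{i=0}^{k-2}(1+ir)^2$, which has order $k^3$.

More is known for $r=0$. Klartag and Regev \cite{KR} showed for orthogonal pairs that
$P_R(A_1,A_2)=(1+o(1))\sigma(A_1)\sigma(A_2)$ when
$\log\frac2{\sigma(A_1)}\log\frac2{\sigma(A_2)}=o(n)$. For $k$ orthogonal vectors, \cite{GL}
obtains $\Omega_k(\sigma(A)^k)$ when $\sigma(A)\ge C_k\exp(-cn^{1/3})$.

Guruswami and Li ask for explicit bounds for exponentially small sets, for a density version of
the theorem of Matou\v sek and R\"odl \cite{MR} that simplices of circumradius less than $1$
are sphere Ramsey, and for a density theorem for general triples. They also leave open a
question of Brakensiek, Guruswami and Sandeep \cite{BGS}, which asks for a lower bound on
$P_{R_{k,r}}(A,\dots,A,-A,\dots,-A)$.

\paragraph{Sets with no copy.}
Let $M_n(R)$ be the supremum of $\sigma(A)$ over sets containing no copy of $R$. The strong
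Ramsey theorem of Frankl and R\"odl \cite{FR} implies that $M_n(R)$ decays exponentially for
each fixed $R$, but does not identify the rate. (Averaging over rotations of their finite
configurations also yields one-set counting bounds, with unspecified exponents.) Castro-Silva,
de Oliveira Filho, Slot and Vallentin \cite{COSV} gave explicit exponential bounds for
$R_{k,r}$ with $r>0$. For $k$ orthogonal vectors, Zakharov \cite{Z} proved
\begin{equation}\label{eq:Z}
M_n(I_k)\le\exp\bigl(-c\min\{\sqrt n,\,n/k\}\bigr),
\end{equation}
and pointed out the gap to the lower bound $(1-1/k+o(1))^{n/2}$ for $k\lesssim\sqrt n$.
Recently Ibiapina, Gomes, Pio, Belo and Ferreira \cite{IGPBF} proved the double cap conjecture,
which determines $M_n(I_2)$ exactly, together with its two-set form. Their theorem concerns the
case $k=2$, $r=0$, $P_R=0$. In that case it is more precise than ours, and we claim nothing new
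there.

\subsection{New results}

Call $p\in(0,\infty)^k$ \emph{admissible} if $R\succeq\diag(p)$. This forces $p_i\le1$. The
choice $p_1=\dots=p_k=\lambda_{\min}(R)$ is always admissible. Define
\[
d_n(\alpha)=1-\alpha^{2/n}\quad(0\le\alpha\le1),\qquad
\gamma(x)=\frac{x}{x-3}\,x^{2/(x-2)}\quad(x>3).
\]
The function $\gamma$ is decreasing, and $\gamma(x)=1+O(\frac{\log x}x)$ as $x\to\infty$.

\begin{theorem}\label{thm:main}
Let $k\ge2$ and $n>3k$, and let $p$ be admissible for $R$. For all measurable
$A_1,\dots,A_k\subseteq\Sn$,
\[
d_n\bigl(P_R(A_1,\dots,A_k)\bigr)\le\gamma(n/k)\sum_{i=1}^k\frac{d_n(\sigma(A_i))}{p_i}.
\]
\end{theorem}

There is no restriction on the measures of the sets, and $k$ and $R$ may depend on $n$.

\begin{corollary}\label{cor:power}
In the setting of Theorem~\ref{thm:main}, put $\gamma=\gamma(n/k)$ and
$L=\sum_i p_i^{-1}\log\frac1{\sigma(A_i)}$. If $\gamma L\le n/4$, then
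$P_R(A_1,\dots,A_k)\ge\exp(-\gamma L-2\gamma^2L^2/n)$. Hence for fixed $k$ and large $n$,
\[
P_R(A_1,\dots,A_k)\ge
\begin{cases}
(1-o(1))\prod_i\sigma(A_i)^{1/p_i}&\text{if }L=o(\sqrt n),\\[2pt]
\prod_i\sigma(A_i)^{(1+o(1))/p_i}&\text{if }L=o(n),\\[2pt]
\prod_i\sigma(A_i)^{2/p_i}&\text{if }L\le n/5.
\end{cases}
\]
\end{corollary}

This gives explicit bounds for exponentially small sets and covers every simplex in the
Matou\v sek--R\"odl theorem. In particular it covers every triple not lying on a great circle.
For the other triples of distinct points the density statement is false
(Proposition~\ref{prop:singular}). Taking $A_i=\pm A$ and $p_i=\min\{1-r,\,1+(k-1)r\}$ answers
the question of \cite{BGS}, as stated in \cite{GL}, for all $-\frac1{k-1}<r<1$.

The next result gives the optimal exponent in the main theorem of \cite{GL}.

\begin{theorem}\label{thm:regular}
Let $R=R_{k,r}$ with $-\frac1{k-1}<r<1$, and put
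\[
\kappa=k\quad\text{if }r\ge0,\qquad\qquad\kappa=\frac{k}{1+(k-1)r}\quad\text{if }r\le0.
\]
For $n\ge3k+2$ and every measurable $A\subseteq\Sn$,
\begin{equation}\label{eq:regular}
d_n(P_R(A))\le\frac n{n-1}\,\gamma\Bigl(\frac{n-1}k\Bigr)\,\kappa\,d_n(\sigma(A)).
\end{equation}
Now fix $k$ and $r$, let $n\to\infty$, and let $\alpha=\alpha_n\in(0,1)$.
\begin{enumerate}
\item[(a)] If $\alpha\to0$ and $\log(1/\alpha)=o(n)$, then
$\inf_{\sigma(A)\ge\alpha}P_R(A)=\alpha^{\kappa+o(1)}$.
\item[(b)] If $r\ge0$ and $\log(1/\alpha)=o(\sqrt n)$, then
$\inf_{\sigma(A)\ge\alpha}P_R(A)=(1-o(1))\alpha^k$.
\end{enumerate}
\end{theorem}

For example, take $k=3$ and $r=1/2$. The bound of \cite{GL} is $\Omega(\alpha^{13})$ for
$\alpha\gg n^{-1/6}$. Theorem~\ref{thm:regular} gives the optimal $\alpha^{3+o(1)}$ for all
$\alpha\ge e^{-o(n)}$, and an explicit positive bound down to $\alpha=n^{C}(2/3)^{n/2}$.

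Theorem~\ref{thm:main} is sharp in several further senses. Fix $e\in\Sn$ and write
\[
\capm_n(s)=\sigma\{x:x\cdot e>s\},\qquad
m_R(\alpha_1,\dots,\alpha_k)=\inf\{P_R(A_1,\dots,A_k):\sigma(A_i)\ge\alpha_i\}.
\]
Below, $n^{O(1)}$ denotes a factor between $n^{-C}$ and $n^C$, where $C$ depends only on the
parameters that are held fixed.

\begin{theorem}\label{thm:sharp}
In (a)--(c), $R$ is fixed and $n\to\infty$.
\begin{enumerate}
\item[(a)] Let $\tau(R)=\min\{\sum_i1/p_i:p\text{ admissible}\}$. If $\alpha\to0$ and
$\log(1/\alpha)=o(n)$, then $m_R(\alpha,\dots,\alpha)=\alpha^{\tau(R)+o(1)}$.
\item[(b)] Suppose that $R^{-1}$ has nonnegative entries, which holds if $R_{ij}\le0$ for all
$i\ne j$. Fix $s\in(0,1)^k$ with $s^TR^{-1}s<1$. Then
\[
m_R\bigl(\capm_n(s_1),\dots,\capm_n(s_k)\bigr)=n^{O(1)}\,(1-s^TR^{-1}s)^{n/2},
\]
and concentric caps attain this value up to a factor $n^{O(1)}$.
\item[(c)] If $R^{-1}$ has nonnegative entries, then $M_n(R)=n^{O(1)}\varrho^{\,n}$, where
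$\varrho$ is the circumradius of the simplex $v_1,\dots,v_k$.
\item[(d)] For all $k\ge2$ and $n>3k$,
\[
\capm_n(k^{-1/2})\le M_n(I_k)\le\Bigl(1-\frac1{k\gamma(n/k)}\Bigr)^{n/2}.
\]
Consequently $M_n(I_k)=(1-1/k)^{(1+o(1))n/2}$ whenever $2\le k=o(n)$.
\end{enumerate}
\end{theorem}

Part (d) removes the term $\sqrt n$ from \eqref{eq:Z} and gives the optimal constant in the
exponent for $k=o(n)$. Replacing $(v_i,A_i)$ by $(-v_i,-A_i)$ does not change $P_R$. So part (b)
also gives the exact rate in the two-set Frankl--R\"odl problem at every inner product
$r\in(-1,1)$:
\[
m_{R_{2,r}}\bigl(\capm_n(s_1),\capm_n(s_2)\bigr)
=n^{O(1)}\Bigl(1-\frac{s_1^2+s_2^2+2|r|s_1s_2}{1-r^2}\Bigr)^{n/2}
\]
whenever the expression in parentheses is positive.

\paragraph{Method and credit.}
For Gaussian vectors, $R\succeq\diag(p)$ is the condition in the reverse H\"older inequality of
Chen, Dafnis and Paouris \cite{CDP}, which extends Borell's reverse hypercontractivity
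\cite{Bo}. Heat flow proofs of multilinear inequalities on spheres and groups are due to
Carlen, Lieb and Loss \cite{CLL} and to Barthe, Cordero-Erausquin, Ledoux and Maurey
\cite{BCLM}. Following a nonlinear function of several heat flows is the approach of Mossel and
Neeman \cite{MN} and Ledoux \cite{Le}.

On the sphere the Gaussian inequality fails, since sets of positive measure can contain no
copy. We use a function that depends on the dimension. Its expectation need not be monotone
along the flow, but its total increase is bounded by the entropy of the sets times one negative
moment of a beta variable. None of the results cited above is used in the proofs.

\section{Proof of Theorem~\ref{thm:main}}

Throughout this section $n>3k$, $p$ is admissible, and
\[
\nu=\frac n2-k,\qquad\mu=\nu-1>0,\qquad K=(n/k)^{k/2}.
\]
Let $\Pi$ be the orthogonal projection onto the span of $x_1,\dots,x_k$, and write
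$z^\perp=(I-\Pi)z$. For $z,x\in\R^n$, let $z\wedge x=(z_ax_b-z_bx_a)_{a<b}\in\R^{\binom n2}$.
If $|x|=1$ and $z\cdot x=0$, then $|z\wedge x|=|z|$. Matrix norms and inner products are
Hilbert--Schmidt.

\begin{lemma}\label{lem:wedge}
For every copy $(x_1,\dots,x_k)$ of $R$ and all $z_1,\dots,z_k\in\R^n$,
\[
\Bigl|\sum_iz_i\wedge x_i\Bigr|^2\ge\sum_ip_i|z_i^\perp|^2.
\]
\end{lemma}

\begin{proof}
Put $Z=\sum_iz_ix_i^T$ and $\Omega=Z-Z^T$. The left side equals $\frac12\|\Omega\|^2$. Since
$Z\Pi=Z$, we have $(I-\Pi)\Omega\Pi=(I-\Pi)Z$. The block $\Pi\Omega(I-\Pi)$ is the negative
transpose of this one. Keeping only these two blocks gives
\[
\tfrac12\|\Omega\|^2\ge\|(I-\Pi)Z\|^2=\sum_{i,j}R_{ij}\,z_i^\perp\cdot z_j^\perp
\ge\sum_ip_i|z_i^\perp|^2.
\]
The last step applies $R\succeq\diag(p)$ in each of the $n$ coordinates.
\end{proof}

\begin{lemma}\label{lem:beta}
Let $(x_1,\dots,x_k)$ be a random copy and fix $i$. Let $w$ be a unit vector orthogonal to
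$x_i$ that depends only on $x_i$. Then $B=|w^\perp|^2$ is almost surely positive, and
$\E[B^{-\nu}\mid x_i]\le K$.
\end{lemma}

\begin{proof}
Let $H$ be the hyperplane orthogonal to $x_i$. Given $x_i$, the law of the copy is invariant
under rotations fixing $x_i$. So $H\cap\operatorname{span}(x_1,\dots,x_k)$ is a uniformly random
$(k-1)$-dimensional subspace of $H$, and $B$ is the squared distance from $w$ to it. Thus $B$
has conditional law $\mathrm{Beta}(m,\frac{k-1}2)$, where $m=\frac{n-k}2$.

Increasing the second parameter to the integer $b=\lfloor k/2\rfloor$ makes a beta variable
stochastically smaller. Since $m-\nu=k/2>0$, it follows that
\[
\E[B^{-\nu}\mid x_i]\le\frac{\Gamma(m-\nu)\Gamma(m+b)}{\Gamma(m)\Gamma(m-\nu+b)}
=\prod_{j=0}^{b-1}\frac{m+j}{m-\nu+j}\le\Bigl(\frac{n-k}k\Bigr)^b\le K.\qedhere
\]
\end{proof}

The next proposition is the main step.

\begin{proposition}\label{prop:flow}
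Suppose that $\alpha_i=\sigma(A_i)>0$ for all $i$. Put $P=P_R(A_1,\dots,A_k)$ and
\[
S=\sum_i\frac{1-\alpha_i^{1/\mu}}{p_i},\qquad L=\sum_i\frac{\log(1/\alpha_i)}{p_i}.
\]
Then for every $u>0$,
\begin{equation}\label{eq:flow}
u^{-\mu}P\ge(u+S)^{-\mu}-\frac{KL}\mu.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the functional.}
Let $\Delta$ and $\nabla$ be the Laplacian and gradient on $\Sn$, and let
$f_i(t,\cdot)=e^{t\Delta}(\one_{A_i}/\alpha_i)$. For $t>0$ this is a smooth probability density
with $0<f_i\le1/\alpha_i$. It converges in $L^2$ to $\one_{A_i}/\alpha_i$ as $t\to0$, and to $1$
as $t\to\infty$. For $y\in\prod_i(0,1/\alpha_i]$ define
\[
\phi(y)=u+\sum_i\frac{y_i^{-1/\mu}-\alpha_i^{1/\mu}}{p_i}\ \ge u,\qquad J(y)=\phi(y)^{-\mu}.
\]
The function $J$ is smooth there. It extends continuously to the compact box
$\prod_i[0,1/\alpha_i]$, with value $0$ when some $y_i=0$. Let
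\[
F(t)=\E\,J\bigl(f_1(t,x_1),\dots,f_k(t,x_k)\bigr).
\]
Each $x_i$ has law $\sigma$, so the arguments of $J$ converge in probability as $t\to0$ and as
$t\to\infty$. Bounded convergence gives
\begin{equation}\label{eq:ends}
F(0+)=u^{-\mu}P,\qquad F(\infty)=(u+S)^{-\mu}.
\end{equation}

\emph{Step 2: the derivative.}
For $a<b$ let $E_{ab}=e_ae_b^T-e_be_a^T$. For a smooth function $g$ on $SO(n)$, let
$D_{ab}g(U)=\frac d{ds}g(e^{sE_{ab}}U)|_{s=0}$, and write $Dg=(D_{ab}g)_{a<b}$. Invariance of
Haar measure gives $\E[g\,D_{ab}g']=-\E[g'D_{ab}g]$. If $g(U)=h(x)$, where $x=Uv$ and $|v|=1$,
then
\[
Dg=\nabla h(x)\wedge x,\qquad\sum_{a<b}D_{ab}^2g=\Delta h(x).
\]
The second identity is the standard formula
$\Delta=\sum_{a<b}(x_a\partial_b-x_b\partial_a)^2$.

Fix $t>0$ and put
\[
g_i=f_i(t,x_i),\qquad a_i=g_i^{-1/\mu},\qquad w_i=(\nabla\log f_i)(t,x_i).
\]
These depend on $U$ only through $x_i$, and $w_i\cdot x_i=0$. We have
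$\partial_tg_i=\sum_{a<b}D_{ab}^2g_i$ and $Dg_i=g_i\,(w_i\wedge x_i)$. Write $J_i,J_{ij}$ for the
partial derivatives of $J$, and evaluate them and $\phi$ at $(g_1,\dots,g_k)$. Integration by
parts gives
\[
F'(t)=\E\sum_iJ_i\sum_{a<b}D_{ab}^2g_i
=-\E\sum_{i,j}g_ig_jJ_{ij}\,(w_i\wedge x_i)\cdot(w_j\wedge x_j).
\]
Direct differentiation gives $J_i=\phi^{-\mu-1}g_i^{-1-1/\mu}/p_i$ and
\[
g_ig_jJ_{ij}=\frac{\mu+1}\mu\,\phi^{-\mu-2}
\Bigl(\frac{a_ia_j}{p_ip_j}-\delta_{ij}\,\phi\,\frac{a_i}{p_i}\Bigr).
\]
Therefore
\begin{equation}\label{eq:derivative}
F'(t)=\frac{\mu+1}\mu\,\E\Biggl[\phi^{-\mu-2}\Biggl(\phi\sum_i\frac{a_i}{p_i}|w_i|^2
-\Bigl|\sum_i\frac{a_i}{p_i}\,w_i\wedge x_i\Bigr|^2\Biggr)\Biggr].
\end{equation}

\emph{Step 3: bounding the derivative.}
Put $B_i=|w_i^\perp|^2/|w_i|^2$, with $B_i=1$ if $w_i=0$. Apply Lemma~\ref{lem:wedge} with
$z_i=a_iw_i/p_i$ in \eqref{eq:derivative}. This gives
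\[
F'(t)\le\frac1\mu\sum_i\E\Bigl[\frac{a_i}{p_i}|w_i|^2\,(\mu+1)\phi^{-\mu-2}(\phi-a_iB_i)\Bigr].
\]
The convex function $y\mapsto y^{-\mu-1}$ lies above its tangent at $\phi$. So for all $y>0$,
\[
(\mu+1)\phi^{-\mu-2}(\phi-y)\le y^{-\mu-1}-\phi^{-\mu-1}\le y^{-\mu-1}.
\]
Take $y=a_iB_i$, and recall that $a_i^{-\mu}=g_i$ and $\mu+1=\nu$. Then condition on $x_i$ and
use Lemma~\ref{lem:beta}. We obtain
\begin{equation}\label{eq:fisher}
F'(t)\le\frac1\mu\sum_i\frac1{p_i}\E\bigl[g_i|w_i|^2B_i^{-\nu}\bigr]
\le\frac K\mu\sum_i\frac1{p_i}\int f_i\,|\nabla\log f_i|^2\,d\sigma.
\end{equation}

\emph{Step 4: integration in time.}
The entropy $H_i(t)=\int f_i\log f_i\,d\sigma$ satisfies $0\le H_i\le\log(1/\alpha_i)$ and
$H_i'(t)=-\int f_i|\nabla\log f_i|^2\,d\sigma$. Integrating \eqref{eq:fisher} therefore gives
$F(t_2)-F(t_1)\le KL/\mu$ for all $0<t_1<t_2$. Now let $t_1\to0$ and $t_2\to\infty$, and use
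\eqref{eq:ends}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $\alpha_i=\sigma(A_i)$, $\beta_i=\alpha_i^{2/n}$ and $T=\sum_i(1-\beta_i)/p_i$. We must show
that $d_n(P)\le\gamma(n/k)T$. If some $\beta_i\le k/n$, then $p_i\le1$ gives
$\gamma(n/k)T\ge\frac{n-k}{n-3k}\ge1$, and there is nothing to prove. If all $\alpha_i=1$, then
$P=1$. So we may assume that all $\beta_i>k/n$ and that $S,L>0$.

Let $\eta=(S^\mu KL/\mu)^{1/\nu}$. We claim that
\begin{equation}\label{eq:eta}
1-P^{1/\nu}\le\eta.
\end{equation}
This is trivial if $\eta\ge1$. Otherwise take $u=S(1-\eta)/\eta$ in \eqref{eq:flow}, so that
$u+S=S/\eta$. Then
\[
P\ge(1-\eta)^\mu-\frac{(1-\eta)^\mu}{\eta^\mu}\cdot\frac{S^\mu KL}{\mu}
=(1-\eta)^\mu(1-\eta)=(1-\eta)^\nu,
\]
which proves \eqref{eq:eta}.

Put $c=n/(2\mu)>1$. Bernoulli's inequality gives
$1-\alpha_i^{1/\mu}=1-\beta_i^c\le c(1-\beta_i)$, so $S\le cT$. Also
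\[
\frac{\log(1/\alpha_i)}\mu=c\log\frac1{\beta_i}\le c\,\frac{1-\beta_i}{\beta_i}
\le c\,\frac nk\,(1-\beta_i),
\]
so $L/\mu\le c(n/k)T$. Since $\nu\le n/2$, we conclude that
\[
d_n(P)\le1-P^{1/\nu}\le\eta\le c\,(Kn/k)^{1/\nu}\,T
=\frac n{n-2k-2}\Bigl(\frac nk\Bigr)^{\frac{k+2}{n-2k}}T\le\gamma(n/k)\,T.
\]
The last step uses $2k+2\le3k$ and $k+2\le2k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:power}]
Since $d_n(\alpha)\le\frac2n\log\frac1\alpha$, Theorem~\ref{thm:main} gives
$P_R\ge(1-2\gamma L/n)^{n/2}$. Now use $\log(1-y)\ge-y-y^2$ for $0\le y\le\frac12$. The three
cases follow from $\gamma=1+O_k(\frac{\log n}n)$. For the last one, $\gamma\le5/4$ suffices.
\end{proof}

\section{Proof of Theorem~\ref{thm:sharp}}

\paragraph{Measures of caps.}
Under $\sigma$, the variable $x\cdot e$ has density $\omega_n(1-t^2)^{(n-3)/2}$ on $[-1,1]$,
where $\omega_n\ge c_0\sqrt n$ for an absolute constant $c_0>0$. For $0\le s<s+h\le1$ this gives
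\[
c_0\sqrt n\,h\,\bigl(1-(s+h)^2\bigr)^{n/2}\le\capm_n(s)\le(1-s^2)^{(n-1)/2}.
\]
For the lower bound, integrate over $[s,s+h]$. For the upper bound, substitute
$t^2=s^2+(1-s^2)y^2$ and note that $dt\le(1-s^2)\,dy$. Taking $h=1/n$ and $h=n^{-1/2}$
respectively, we get
\begin{align}
\capm_n(s)&=n^{O(1)}(1-s^2)^{n/2}&&\text{for fixed }s\in(0,1),\label{eq:cap1}\\
\capm_n(s)&=(1-s^2)^{(1+o(1))n/2}&&\text{if }0<s\le3/4\text{ and }ns^2\to\infty.\label{eq:cap2}
\end{align}
Suppose that $\alpha\to0$ and $\log(1/\alpha)=o(n)$, and fix $\varepsilon\in(0,1)$. By
\eqref{eq:cap2}, the number
\begin{equation}\label{eq:s}
s_*=\sqrt{2(1-\varepsilon)\log(1/\alpha)/n}
\end{equation}
satisfies $\capm_n(s_*)=\alpha^{1-\varepsilon+o(1)}\ge\alpha$ for large $n$.

\begin{lemma}\label{lem:caps}
Suppose that $R^{-1}$ has nonnegative entries. Let $s\in(0,1)^k$ and $Q=s^TR^{-1}s$.
\begin{enumerate}
\item[(i)] There is an admissible $p$ with $\sum_is_i^2/p_i=Q$.
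\item[(ii)] Let $C_i=\{x\in\Sn:x\cdot e>s_i\}$. If $Q<1$, then
$P_R(C_1,\dots,C_k)\le\capm_n(\sqrt Q)$. If $Q\ge1$, then $C_1\times\dots\times C_k$ contains no
copy of $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
The vector $b=R^{-1}s$ has positive entries. Put $p_i=s_i/b_i$, so that
$\sum_is_i^2/p_i=Q$. For all $y\in\R^k$,
\[
y^TR^{-1}y\le\frac12\sum_{i,j}(R^{-1})_{ij}\Bigl(y_i^2\frac{s_j}{s_i}+y_j^2\frac{s_i}{s_j}\Bigr)
=\sum_i\frac{y_i^2}{p_i}.
\]
Thus $R^{-1}\preceq\diag(p)^{-1}$, which proves (i).

For any copy, the vector $z=\sum_ib_ix_i$ satisfies $|z|^2=b^TRb=Q$. If $x_i\in C_i$ for all
$i$, then $z\cdot e>Q$, that is, $(z/|z|)\cdot e>\sqrt Q$. This is impossible if $Q\ge1$. For a
random copy, $z/|z|$ is uniform on $\Sn$. This proves (ii).
\end{proof}

\paragraph{Part (b).}
If $R_{ij}\le0$ for $i\ne j$, then $I-R$ has nonnegative entries and all its eigenvalues are
less than $1$. By the Perron--Frobenius theorem its spectral radius is less than $1$. So
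$R^{-1}=\sum_{j\ge0}(I-R)^j$ has nonnegative entries, as claimed.

Let $Q=s^TR^{-1}s<1$. If $\sigma(A_i)\ge\capm_n(s_i)$, then
$d_n(\sigma(A_i))\le s_i^2+O(\frac{\log n}n)$ by \eqref{eq:cap1}. Theorem~\ref{thm:main}, with
$p$ from Lemma~\ref{lem:caps}(i), gives $d_n(P_R)\le Q+O(\frac{\log n}n)$. Hence
$P_R\ge n^{-C}(1-Q)^{n/2}$. Lemma~\ref{lem:caps}(ii) and \eqref{eq:cap1} give the matching upper
bound for concentric caps.

\paragraph{Parts (c) and (d).}
Let $q=\one^TR^{-1}\one$. The squared distance from the origin to the affine hull of the $v_i$
is $\min\{b^TRb:\sum_ib_i=1\}=1/q$. So $\varrho^2=1-1/q$, and $q>1$.

Apply Lemma~\ref{lem:caps} with all $s_i=q^{-1/2}$, so that $Q=1$. By (ii), the cap
$\{x\cdot e>q^{-1/2}\}$ contains no copy. By (i), some admissible $p$ has $\sum_i1/p_i=q$. If
$A$ contains no copy, then $P_R(A)=0$, and Theorem~\ref{thm:main} gives
$1\le\gamma(n/k)\,q\,d_n(\sigma(A))$. Thus for all $n>3k$,
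\[
\capm_n(q^{-1/2})\le M_n(R)\le\Bigl(1-\frac1{q\gamma(n/k)}\Bigr)^{n/2}.
\]
Part (c) follows from \eqref{eq:cap1} and $\gamma(n/k)=1+O_k(\frac{\log n}n)$. For $R=I_k$ we
have $q=k$, and part (d) follows from \eqref{eq:cap2} and $\gamma(n/k)\to1$.

\paragraph{Part (a).}
The lower bound on $m_R$ is Corollary~\ref{cor:power}. For the upper bound, semidefinite duality
gives
\[
\tau:=\tau(R)=\min\{\tr Y:Y\text{ diagonal},\ Y\succeq R^{-1}\}
=\max\{\tr(R^{-1}G):G\succeq0,\ G_{ii}=1\}.
\]
Both programs are strictly feasible, so both optima are attained, and optimal $Y$ and $G$
satisfy $YG=R^{-1}G$. Write $G=W^TW$, where the $n\times k$ matrix $W$ has unit columns
$u_1,\dots,u_k$. With $s_*$ as in \eqref{eq:s}, let $A_i=\{x\in\Sn:x\cdot u_i>s_*\}$. Then
$\sigma(A_i)\ge\alpha$ for large $n$.

The matrix with columns $x_1,\dots,x_k$ equals $VR^{1/2}$, where $V$ is a uniformly random
$n\times k$ matrix with orthonormal columns. Put $N=WYR^{1/2}$. Then
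\[
\|N\|^2=\tr(YGYR)=\tr(R^{-1}GYR)=\tr(GY)=\tau,\qquad
\langle N,V\rangle=\sum_iY_{ii}\,u_i\cdot x_i.
\]
Since $Y_{ii}>0$, the event that $x_i\in A_i$ for all $i$ implies $\langle N,V\rangle>s_*\tau$.

We bound this tail by the usual comparison with a Gaussian matrix. A standard Gaussian
$n\times k$ matrix $\Xi$ has polar decomposition $\Xi=V(\Xi^T\Xi)^{1/2}$, where the factors are
independent and $V$ is uniform. By symmetry $\E(\Xi^T\Xi)^{1/2}=\theta I$ for some $\theta>0$.
The law of large numbers and Fatou's lemma give $\theta\ge(1-o(1))\sqrt n$. Since
$\E[\Xi\mid V]=\theta V$, Jensen's inequality gives, for every real $\lambda$,
\[
\E e^{\lambda\theta\langle N,V\rangle}\le\E e^{\lambda\langle N,\Xi\rangle}=e^{\lambda^2\tau/2}.
\]
Markov's inequality with $\lambda=\theta s_*$ now yields
\[
P_R(A_1,\dots,A_k)\le e^{-\theta^2s_*^2\tau/2}\le\alpha^{(1-\varepsilon-o(1))\tau}.
\]
As $\varepsilon$ was arbitrary, this proves (a).\qed

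\section{Proof of Theorem~\ref{thm:regular}}

\paragraph{The inequality \eqref{eq:regular}.}
If $r\le0$, apply Theorem~\ref{thm:main} with $p_i=\lambda_{\min}(R)=1+(k-1)r$, and use that
$\gamma$ is decreasing.

Let $r>0$, and let $(z,y_1,\dots,y_k)$ be a uniformly random orthonormal $(k+1)$-tuple. The
vectors $x_i=\sqrt r\,z+\sqrt{1-r}\,y_i$ form a uniformly random copy of $R$. Let $a(z)$ be the
normalized measure of
\[
A_z=\{y\in\Sn:y\cdot z=0,\ \sqrt r\,z+\sqrt{1-r}\,y\in A\}
\]
in the unit sphere of the hyperplane orthogonal to $z$. Then $\E a(z)=\sigma(A)$.

Given $z$, the $y_i$ form a uniformly random orthonormal tuple in that hyperplane. Apply
Theorem~\ref{thm:main} in dimension $n-1>3k$, with Gram matrix $I_k$ and $p_i=1$. Writing
$\ell=\frac{n-1}2$ and $c=k\gamma(\frac{n-1}k)>1$, we get
\[
\Pr(x_1,\dots,x_k\in A\mid z)\ge\Psi(a(z)),\qquad
\Psi(a)=\bigl(1-c(1-a^{1/\ell})\bigr)_+^{\ell}.
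\]
The derivative $\Psi'(a)=c\,\bigl(c-(c-1)a^{-1/\ell}\bigr)_+^{\ell-1}$ is nondecreasing, so
$\Psi$ is convex on $[0,1]$. Jensen's inequality gives $P_R(A)\ge\Psi(\sigma(A))$. Therefore
\[
d_n(P_R(A))\le d_{n-1}(P_R(A))\le c\,d_{n-1}(\sigma(A))\le c\,\frac n{n-1}\,d_n(\sigma(A)),
\]
where the last step is Bernoulli's inequality. This proves \eqref{eq:regular}.

The lower bounds in (a) and (b) follow from \eqref{eq:regular} by the calculation in the proof
of Corollary~\ref{cor:power}, with $L=\kappa\log(1/\alpha)$.

\paragraph{Upper bound for $r<0$.}
Take $A=\{x\cdot e>s_*\}$ with $s_*$ as in \eqref{eq:s}. Here $\one^TR^{-1}\one=\kappa$. So
Lemma~\ref{lem:caps}(ii) and \eqref{eq:cap2} give
$P_R(A)\le\capm_n(\sqrt\kappa\,s_*)=\alpha^{(1-\varepsilon+o(1))\kappa}$, for every fixed
$\varepsilon\in(0,1)$.

\paragraph{Upper bound for $r\ge0$.}
It suffices to find a set with $\sigma(A)=\alpha$ and $P_R(A)\le\alpha^k$. Partition $\Sn$ into
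finitely many Borel cells $C$ of positive measure and diameter less than $\sqrt{2-2r}$. The
points of any copy then lie in distinct cells. The function
\[
\psi_C(x)=\sigma\{y\in C:y\cdot e\le x\cdot e\}/\sigma(C)
\]
is uniformly distributed on $[0,1]$ when $x$ is uniform on $C$. Choose independent uniform
variables $\xi_C\in[0,1]$, and set
\[
A=\bigcup_C\{x\in C:(\psi_C(x)+\xi_C)\bmod1\in[0,\alpha)\}.
\]
Every outcome has $\sigma(A)=\alpha$. Points in distinct cells belong to $A$ independently, each
with probability $\alpha$. By Fubini's theorem $\E_\xi P_R(A)=\alpha^k$, so some outcome has
$P_R(A)\le\alpha^k$.\qed

\section{Linear independence, and what remains open}\label{sec:limits}

The following simple examples show that the hypothesis $R\succ0$ cannot be dropped.

\begin{proposition}\label{prop:singular}
Fix a singular Gram matrix $R$.
\begin{enumerate}
\item[(i)] There are open hemispheres $A_1,\dots,A_k$ with $P_R(A_1,\dots,A_k)=0$.
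\item[(ii)] If $v_1,\dots,v_k$ are affinely independent, then $\liminf_nM_n(R)>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\lambda\ne0$ with $R\lambda=0$. Every copy satisfies $\sum_i\lambda_ix_i=0$.

For (i), take $A_i=\{x:\lambda_i\,x\cdot e>0\}$ when $\lambda_i\ne0$, and any open hemisphere
otherwise. A copy in $A_1\times\dots\times A_k$ would have $\sum_i\lambda_i\,x_i\cdot e>0$.

For (ii), affine independence lets us normalize $\sum_i\lambda_i=1$. Let
\[
A=\Bigl\{x\in\Sn:|\sqrt n\,x\cdot e-1|<1\big/\textstyle\sum_i|\lambda_i|\Bigr\}.
\]
Any $x_1,\dots,x_k\in A$ satisfy $\sum_i\lambda_i\sqrt n\,x_i\cdot e>0$, so $A$ contains no copy.
Since $\sqrt n\,x\cdot e$ converges in law to a standard Gaussian, $\sigma(A)$ has a positive
limit.
\end{proof}

Thus an affinely independent configuration satisfies a density theorem if and only if its
circumradius is less than $1$. This includes every triple of distinct points on the sphere.

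We do not treat the one-set problem for affinely dependent configurations. Nor do we determine
the optimal one-set exponent for every nonregular simplex, since Theorem~\ref{thm:sharp}(a)
allows $k$ different sets. At measures $e^{-\Theta(n)}$, our lower bounds are shown to be sharp
only under the hypothesis of Theorem~\ref{thm:sharp}(b), up to sign changes of the $v_i$. In
particular, the exact one-set rate for $R_{k,r}$ with $r>0$ at that scale is not determined here.

\begin{thebibliography}{99}

\bibitem{BCLM} F.~Barthe, D.~Cordero-Erausquin, M.~Ledoux and B.~Maurey,
Correlation and Brascamp--Lieb inequalities for Markov semigroups,
\emph{Int. Math. Res. Not.} (2011), 2177--2216.

\bibitem{Bo} C.~Borell, Positivity improving operators and hypercontractivity,
\emph{Math. Z.} 180 (1982), 225--234.

\bibitem{BGS} J.~Brakensiek, V.~Guruswami and S.~Sandeep,
SDPs and robust satisfiability of promise CSP, \emph{Proc. STOC} 2023.

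\bibitem{CLL} E.~Carlen, E.~Lieb and M.~Loss,
A sharp analog of Young's inequality on $S^N$ and related entropy inequalities,
\emph{J. Geom. Anal.} 14 (2004), 487--520.

\bibitem{COSV} D.~Castro-Silva, F.~M.~de Oliveira Filho, L.~Slot and F.~Vallentin,
A recursive Lov\'asz theta number for simplex-avoiding sets, arXiv:2106.09360.

\bibitem{CDP} W.-K.~Chen, N.~Dafnis and G.~Paouris,
Improved H\"older and reverse H\"older inequalities for Gaussian random vectors,
\emph{Adv. Math.} 280 (2015), 643--689.

\bibitem{FR} P.~Frankl and V.~R\"odl, Strong Ramsey properties of simplices,
\emph{Israel J. Math.} 139 (2004), 215--236.

\bibitem{GL} V.~Guruswami and S.~Li, Density Frankl--R\"odl on the sphere,
\emph{APPROX/RANDOM 2025}, LIPIcs 353, 44:1--44:18; arXiv:2505.09839.

\bibitem{IGPBF} A.~Ibiapina, C.~Gomes, A.~Pio, S.~Belo and E.~Ferreira,
An orthogonality inequality in $\mathbb{RP}^{n-1}$ and the double-cap conjecture,
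arXiv:2610.27523.

\bibitem{KR} B.~Klartag and O.~Regev,
Quantum one-way communication is exponentially stronger than classical communication,
arXiv:1009.3640.

\bibitem{Le} M.~Ledoux,
Remarks on Gaussian noise stability, Brascamp--Lieb and Slepian inequalities,
in \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 2116, Springer, 2014.

\bibitem{MR} J.~Matou\v sek and V.~R\"odl, On Ramsey sets in spheres,
\emph{J. Combin. Theory Ser. A} 70 (1995), 30--44.

\bibitem{MN} E.~Mossel and J.~Neeman, Robust optimality of Gaussian noise stability,
\emph{J. Eur. Math. Soc.} 17 (2015), 433--482.

\bibitem{Z} D.~Zakharov, Spherical sets avoiding orthonormal bases, arXiv:2310.06821.

\end{thebibliography}
\end{document}
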